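\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newenvironment{proof}{\noindent{\bf Proof}:}{\hfill$\square$\vskip 4mm}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{cond}[proposition]{Conditions}
\numberwithin{equation}{subsection}
\newcommand{\zz}{{\bf Z}}
\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\gm}{{\bf G}_m}
\newcommand{\one}{{\bf 1}}
\newcommand{\oo}{\otimes}
\newcommand{\sr}{\rightarrow}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\DP}{{\mathcal D}_{\bf P}}
\newcommand{\ih}{\underline{Hom}}
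\DeclareMathOperator*{\colim}{colim}
\begin{document}
\begin{center}
{\Large\bf Inverting the projective line:\\[1mm]
blow-ups and cancellation without homotopy invariance}\\
\vskip 4mm
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 4mm
\tableofcontents

\subsection{Introduction}
Let $S$ be a scheme, possibly derived, and $Shv_*(S)$ the
$\infty$-category of pointed Zariski sheaves of spaces on smooth
$S$-schemes. Write $T$ for the projective line pointed at infinity. The
category $MS(S)$ of motivic spectra of Annala, Hoyois and Iwasa
\cite{AHI}, in which the affine line is not contracted, is obtained from
$Shv_*(S)$ in three steps. One stabilizes, one forces the blow-up squares
of affine spaces at the origin to be cocartesian, and one inverts $T$.
Our first result (Theorem \ref{mainA}) is that the first two steps follow
from the third: the functor
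$$Shv_*(S)[T^{-1}]\sr MS(S)$$
is an equivalence for every $S$.

Our second result determines what inverting $T$ does in the presence of
transfers. Let $k$ be a field of characteristic zero and $\cD$ the
derived category of Nisnevich sheaves with transfers over $k$, with no
homotopy condition imposed. Call a complex $F$ {\em $\PP^1$-homotopy
invariant} if the two restrictions $\ih(\PP^1,F)\sr F$ to $0$ and to
$\infty$ agree in $\cD$. We prove that these complexes form a tensor
localization $\DP$ of $\cD$, and that for all $K,K'$ in $\DP$ the map
$$Hom(K,K')\sr Hom(T\oo K,T\oo K')$$
is bijective (Theorem \ref{mainB}). It follows that a complex with
transfers is the zeroth term of a $T$-spectrum with transfers if and only
if it is $\PP^1$-homotopy invariant, and that there is then a unique
effective such spectrum (Corollary \ref{recog}). The category $\DP$
contains $DM^{eff}(k)$, and also complexes such as the structure sheaf
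which are not $\A^1$-invariant.

The category $Shv_*(S)[T^{-1}]$ was introduced by Annala and Iwasa
\cite{AI}. They point out that it may fail to be stable, and they treat
blow-up excision, and the splitting property which they call being
fundamental, as additional conditions. In \cite{AHI} the second condition
is derived from the first together with stability, and so are $\PP^1$-homotopy
invariance and weighted $\A^1$-invariance. Our argument runs in the
opposite direction. The closest result known to us is \cite[Theorem
19.1]{Cat}, which deduces blow-up excision from a condition on the
projective line in a setting where transfers are part of the structure.
No transfers are available in Theorem \ref{mainA}, and the proof is
different. For $\A^1$-invariant complexes over a perfect field,
cancellation is Voevodsky's theorem \cite{V}. Merici and Saito \cite{MeS}
proved cancellation theorems for reciprocity sheaves and cube-invariant
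sheaves, at the level of sheaves rather than complexes. A theory without
transfers which is neither $\A^1$-invariant nor $T$-stable is developed by
Tang \cite{Tang}.

Both of our proofs rest on Voevodsky's observation \cite{V} that a trace,
together with control of the permutation of two copies of an object, gives
cancellation for that object. In Section 2 we apply it to the simplicial
circle. In Section 3 we prove blow-up excision, using the familiar
presentation of a blow-up as a change of quotient by $\gm$ (see
\cite{Wl}). These two sections are valid over any base. In Section 4 we
construct $\DP$, and in Section 5 we prove the cancellation theorem. The
trace used there is a version of Voevodsky's, defined on Nisnevich
cohomology with the help of flattening as in \cite{FV}. This step uses
resolution of singularities. We do not prove Theorem \ref{mainB} in
positive characteristic.

Categories are $\infty$-categories, and equalities of morphisms are meant
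in the homotopy category. The notation $\cC[T^{-1}]$ stands for the
universal presentably symmetric monoidal category under $\cC$ in which $T$
is invertible \cite{Rob}. Smooth schemes over $\zz$ or $k$ are separated
and of finite type. We use the coordinate $t=x/y$ on $\PP^1$.

\subsection{Inverting the projective line}
In this section and the next, $\cC$ is a pointed presentably symmetric
monoidal category and $M:Shv_*(\zz)\sr\cC$ is a symmetric monoidal functor
which preserves colimits. For a smooth scheme $X$ put $[X]=M(X_+)$. We
write $T$ also for $M(\PP^1,\infty)$, and $e:\one\sr T$ for the morphism
given by the point $0$.

\begin{lemma}\label{ezero}
If $T$ is invertible then $e=0$.
\end{lemma}
\begin{proof}
The maps $\tau(t)=t+1$ and $\varphi(t)=(t-1)^2/t$ are endomorphisms of
$(\PP^1,\infty)$ over $\zz$. The monoid $End(T)=End(\one)$ is commutative,
so $\varphi\tau=\tau\varphi$ on $T$. Since $\varphi\tau(0)=0$ and
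$\tau\varphi(0)=\infty$, we get $e=\varphi\tau e=\tau\varphi e=0$.
\end{proof}

\begin{lemma}\label{split}
Suppose that $e=0$. Then $T$ is a retract of $\Sigma[\gm]$. If $\cC$ is
stable, there is a morphism $c_0:\one\sr[\gm]$ whose composite with
$[\gm]\sr[\A^1]$ is the morphism given by the origin.
\end{lemma}
\begin{proof}
Let $A=\PP^1-\{\infty\}$ and $A'=\PP^1-\{0\}$. The formulas
$$t\mapsto t+a,\qquad t\mapsto t+\frac{1}{t+a}$$
define two families of endomorphisms of $(\PP^1,\infty)$ parametrized by
$a\in\A^1$, hence two morphisms $[\A^1]\oo T\sr T$. Their composites with
$id\oo e$ are the morphisms $[A]\sr T$ and $[A']\sr T$, which are therefore
zero. In the cofiber sequence
$$\one\sr[A']\sr M(A',\infty)\sr\Sigma\one\sr\Sigma[A']$$
the last morphism has a retraction, so the one before it is zero. The
morphism $M(A',\infty)\sr T$ vanishes on $[A']$, so it factors through
$\Sigma\one$ and is zero as well.

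By Zariski descent, $T$ is the pushout of $[A]$ and $M(A',\infty)$ along
$[\gm]$. This gives a cofiber sequence
$$[A]\vee M(A',\infty)\sr T\sr\Sigma[\gm]$$
whose first morphism is zero. Hence the second has a retraction. In the
stable case $[\gm]\sr[A]\oplus M(A',\infty)$ then has a section. So does
$[\gm]\sr[A]$, and this provides $c_0$.
\end{proof}

\begin{proposition}\label{stable}
If $T$ is invertible then $\cC$ is stable.
\end{proposition}
\begin{proof}
Put $S^1=\Sigma\one$ and $B=T^{-1}\oo[\gm]$. By Lemmas \ref{ezero} and
\ref{split} there are morphisms $i:\one\sr B\oo S^1$ and $r:B\oo
S^1\sr\one$ with $ri=id$. For $f:S^1\oo X\sr S^1\oo Y$ set
$$\rho(f)=(r\oo id_Y)(id_B\oo f)(i\oo id_X):X\sr Y.$$
Clearly $\rho(id_{S^1}\oo g)=g$ for $g:X\sr Y$.

The permutation of $S^1\oo S^1$ equals the reflection of the first factor,
since this holds in pointed spaces. It therefore commutes with
$id_{S^1}\oo f$. In other words, on $S^1\oo S^1\oo X$ it makes no
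difference which of the two circles is used to apply $f$. In the composite
which defines $id_{S^1}\oo\rho(f)$, let $f$ act through the outer circle
instead of the one created by $i$. Then $r$ cancels $i$, and we find
$id_{S^1}\oo\rho(f)=f$.

Thus $\Sigma$ is fully faithful on the homotopy category, so the unit of
the adjunction between suspension and loops is an isomorphism. The counit
is then an isomorphism on suspensions and on their retracts. Every $X$ is a
retract of $\Sigma(B\oo X)$. Hence $\Sigma$ is an equivalence, and $\cC$ is
stable by \cite[Cor.~1.4.2.27]{HA}.
\end{proof}

\begin{lemma}\label{square}
If $T$ is invertible then the morphism $[\gm]\oo T\sr T$ given by
$(\lambda,t)\mapsto\lambda^2t$ equals the one given by the projection.
\end{lemma}
\begin{proof}
As $\cC$ is stable, $T$ is also the fiber of $[\PP^1]\sr\one$. Hence all
families of endomorphisms of $\PP^1$ act on it, pointed or not. Since $T$
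is invertible, the family $t\mapsto\lambda t$ acts by $\chi\oo id_T$ for
some $\chi:[\gm]\sr\one$. The involution $t\mapsto t^{-1}$ acts by a unit
of $End(\one)$, and it conjugates this family into
$t\mapsto\lambda^{-1}t$. So the two families act in the same way. Composing
each with the first, we see that $\lambda^2$ acts as the identity does.
\end{proof}

\subsection{Blow-ups}
We will need the argument of this section a second time, in a category
where $T$ is not invertible. We therefore assume only the following.

\begin{cond}\label{conds}
The category $\cC$ is stable, $e=0$, and the morphism $[\gm]\oo T\sr T$
given by $(\lambda,t)\mapsto\lambda^2t$ equals the one given by the
projection.
\end{cond}

The object $H=[\gm]$ is a commutative algebra in $\cC$ with an
augmentation $H\sr\one$. If $X$ is a pointed sheaf of sets with an action
of $\gm$, then $M(X)$ is an $H$-module, and we put
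$$X_G=M(X)\oo_H\one.$$
An invariant pointed subsheaf $X'\subset X$ gives a cofiber sequence
$X'_G\sr X_G\sr(X/X')_G$. If $W\sr W'$ is a $\gm$-torsor of smooth schemes
then $(W_+)_G=[W']$. Indeed, the bar construction is the \v Cech nerve of
$W\sr W'$, and this morphism has Zariski local sections. Smash products
will always carry the diagonal action.

Call $X$ {\em positive} if the action extends to the multiplicative monoid
$\A^1$ in such a way that $0$ acts by the constant map to the base point.
Call it {\em negative} if it becomes positive when $\lambda$ is replaced by
$\lambda^{-1}$.

\begin{lemma}\label{weights}
Let $X$ be positive or negative. Let $Y$ be a smash product, possibly
empty, of copies of $(\PP^1,\infty)$, on each of which $\gm$ acts by
$t\mapsto\lambda^{\pm1}t$. Then $(X\wedge Y)_G=0$.
\end{lemma}
\begin{proof}
Replacing $\lambda$ by $\lambda^{-1}$ does not change $(X\wedge Y)_G$, so
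we may assume that $X$ is positive. Let $c:\one\sr H$ be the composite of
the morphism $c_0$ of Lemma \ref{split} with the squaring map of $\gm$.
The image of $c$ in $[\A^1]$ is again the origin. In particular the
augmentation takes $c$ to the identity, and $c$ acts by zero on the object
$M(X)$.

By Conditions \ref{conds}, the action of $\lambda^2$ on $M(Y)$ is equal to
the trivial action as a morphism $H\oo M(Y)\sr M(Y)$. So the action of $c$
on the object $N=M(X)\oo M(Y)$ is its action on $M(X)$ tensored with the
identity. This is zero.

Since $H$ is commutative, $c$ acts $H$-linearly on $H$-modules. The colimit
$N[c^{-1}]$ of the iterates of $c$ on $N$ vanishes, because it is computed
on underlying objects. Therefore
$$N\oo_H\one=N\oo_H\one[c^{-1}]=N[c^{-1}]\oo_H\one=0.$$
\end{proof}

\begin{proposition}\label{ebu}
Assume Conditions \ref{conds}. Let $Bl$ be the blow-up of $\A^n$ at the
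origin and $E$ its exceptional divisor. Then $M(Bl/E)\sr M(\A^n,0)$ is an
isomorphism. Equivalently, the blow-up square becomes cocartesian in $\cC$.
\end{proposition}
\begin{proof}
Let $\gm$ act on $\A^n\times\A^1$ by $(v,u)\mapsto(\lambda
v,\lambda^{-1}u)$. The pointed sheaf $V=(\A^n,0)$ is positive, and
$U=(\A^1,0)$ is negative. We claim that the four morphisms
$$((\A^n-0)_+\wedge U)_G\xrightarrow{\ 1\ }(\A^n_+\wedge U)_G
\xrightarrow{\ 2\ }(V\wedge U)_G,$$
$$(V\wedge(\gm)_+)_G\xrightarrow{\ 3\ }(V\wedge\A^1_+)_G
\xrightarrow{\ 4\ }(V\wedge U)_G$$
are isomorphisms. The fibers of 2 and 4 are $U_G$ and $V_G$, which vanish
by Lemma \ref{weights}.

For the other two, note that for a line of weight $w=\pm1$ the sheaf
$\A^1/\gm$ equals $\PP^1/(\PP^1-0)$. It is thus the quotient of
$(\PP^1,\infty)$ by a pointed affine line of weight $-w$. The cofiber of 1
is $((\A^1/\gm)^{\wedge n}\wedge U)_G$, with all the lines of weight $1$.
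It is therefore built by finitely many cofiber sequences from objects
$(U^{\wedge a}\wedge(\PP^1,\infty)^{\wedge b})_G$ with $a\ge1$. These
vanish, because $U^{\wedge a}$ is negative. The cofiber of 3 is
$(V\wedge\A^1/\gm)_G$, with the line of weight $-1$. It is built from
$(V\wedge(\PP^1,\infty))_G$ and from $(V\wedge V')_G$, where $V'$ is a
pointed line of weight $1$. These vanish, because $V$ and $V\wedge V'$ are
positive. The claim is proved.

The invariant map $(v,u)\mapsto uv$ defines $q:(V\wedge U)_G\sr
M(\A^n,0)$. This map makes $\A^n\times\gm$ a $\gm$-torsor over $\A^n$, and
$0\times\gm$ a torsor over the origin. So the composite of 3, 4 and $q$ is
an isomorphism, and hence so is $q$. On the other hand,
$(v,u)\mapsto(uv,[v])$ makes $(\A^n-0)\times\A^1$ a torsor over $Bl$, and
$(\A^n-0)\times0$ a torsor over $E$. So the composite of 1, 2 and $q$ is
the morphism $M(Bl/E)\sr M(\A^n,0)$.
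\end{proof}

We recall from \cite[Prop.~2.2]{AHI} that a Nisnevich sheaf with values in
a stable category, which takes the product of any smooth scheme with any of
these squares to a cartesian square, does the same for every blow-up square
of a smooth scheme along a smooth center. The latter property is called
{\em smooth blow-up excision}.

\begin{theorem}\label{mainA}
Let $S$ be a derived scheme. The category $Shv_*(S)[T^{-1}]$ is stable. For
every smooth $S$-scheme $X$ and every $n\ge1$, the blow-up square of
$X\times0$ in $X\times\A^n$ is cocartesian in it. Consequently
$$Shv_*(S)[T^{-1}]\sr MS(S)$$
is an equivalence. The same is true with Nisnevich sheaves on both sides,
and in that case smooth blow-up excision holds.
\end{theorem}
\begin{proof}
Let $M$ be base change from $\zz$ to $S$, followed by the functor to
$\cC=Shv_*(S)[T^{-1}]$. Conditions \ref{conds} hold by Lemma \ref{ezero},
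Proposition \ref{stable} and Lemma \ref{square}. Now apply Proposition
\ref{ebu} and tensor with $[X]$. By its construction, $MS(S)$ is initial
among the presentably symmetric monoidal categories under $Shv_*(S)$ which
are stable, in which these squares are cocartesian, and in which $T$ is
invertible. We have shown that $\cC$ has the same universal property. The
proof for Nisnevich sheaves is identical, and the last assertion follows
from the result just recalled.
\end{proof}

\begin{remark}\rm
All the theorems about $MS(S)$ in \cite{AHI} therefore hold for the motivic
spectra of \cite{AI} with no further hypothesis. In particular every such
spectrum is fundamental. Likewise, the unstable category $MS^{un}$ of
\cite{AHI} is equivalent to $MS$, since it receives a symmetric monoidal
functor from $Shv_*(S)[T^{-1}]$ and is therefore stable.
\end{remark}

\subsection{$\PP^1$-homotopy invariant complexes}
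Let $k$ be a perfect field. Let $\cD$ and $\cS$ be the unbounded derived
categories of Nisnevich sheaves on smooth $k$-schemes, with and without
transfers. We use the following standard facts (see \cite[\S\S10,
11]{CD}). The categories are compactly generated by the objects
$[X]=\zz_{tr}(X)$ and $\zz[X]$ respectively, which represent Nisnevich
cohomology. The forgetful functor $u:\cD\sr\cS$ is conservative and
preserves colimits. Its left adjoint $A\mapsto A^{tr}$ is symmetric
monoidal and takes $\zz[X]$ to $[X]$. We view objects of $\cS$ as complexes
of presheaves which satisfy Nisnevich descent.

Let $\pi:[\PP^1]\sr T$ be the quotient by $[\infty]$, and
$\iota:T\sr[\PP^1]$ its section with image the cycles of degree zero. The
idempotent $\theta=\iota\pi$ is the identity minus the constant map
$\infty$. Put $\Omega F=\ih(T,F)$. The functor $\Omega$ preserves colimits,
because the objects $T\oo[X]$ are compact.

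\begin{definition}
An object $F$ of $\cD$ is $\PP^1$-homotopy invariant, or simply {\em
invariant}, if $e^*:\Omega F\sr F$ is zero. An object $G$ of $\cD$ or $\cS$
is {\em contractible} if $e\oo id:G\sr T\oo G$ has a retraction.
\end{definition}

An $\A^1$-invariant complex is invariant, since $0$ and $\infty$ are joined
by a chain of two affine lines. The structure sheaf $\mathcal O$ is
invariant, since $\Omega{\mathcal O}=0$.

If $G$ is contractible and $F$ is invariant, then $Hom(G,F)=0$. Indeed,
every morphism $G\sr F$ extends to $T\oo G$, so it factors through
$e^*:\Omega F\sr F$. For the same reason $Hom(G,uF)=0$ for contractible $G$
in $\cS$. Contractibility is preserved by shifts and by tensor products
with arbitrary objects. It is preserved by $\Omega$ and by $u$, as one sees
from the natural morphisms $T\oo\Omega G\sr\Omega(T\oo G)$ and $T\oo uG\sr
u(T\oo G)$.

Regard $\PP^n$ as the space of non-zero polynomials $f(z)$ of degree at
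most $n$, up to scalars, and let $H_n$ be the hyperplane $f(0)=0$. Using
the evident inclusions, put
$$R=\colim_n\ [\PP^n]/[H_n].$$

\begin{lemma}\label{ring}
The object $R$ is contractible, and $e:\one\sr T$ factors through it.
\end{lemma}
\begin{proof}
The maps $\PP^1\times\PP^n\sr\PP^{n+1}$ given by $((x:y),f)\mapsto(xz+y)f$
take $\PP^1\times H_n$ and $\infty\times\PP^n$ into $H_{n+1}$. They define
a morphism $T\oo R\sr R$, and its restriction to the point $0$ is the
identity.

For $f\ne0$, neither $f(t^2)+f(0)(t-1)$ nor $f(t^2)$ is the zero
polynomial. We regard both as binary forms of degree $2n$, for $n\ge1$.
Their divisors are then finite correspondences from $\PP^n$ to $\PP^1$. The
difference of the two is compatible with the passage from $n$ to $n+1$, and
it vanishes on $H_n$. So it defines a morphism $R\sr T$. Its value at the
point $f=1$ is $[0]-[\infty]$, which is $e$.
\end{proof}

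\begin{proposition}\label{loc}
\begin{enumerate}
\item An object $F$ is invariant if and only if $\ih(R,F)=0$. The full
subcategory $\DP$ of invariant objects is closed under limits and colimits.
\item The inclusion of $\DP$ has a symmetric monoidal left adjoint $L$, and
$Le=0$. The objects $L[X]$ are compact generators of $\DP$.
\item The functor $\Omega$ commutes with $L$.
\item For $G$ in $\cD$ and $F$ in $\DP$, the map $Hom_{\cS}(uLG,uF)\sr
Hom_{\cS}(uG,uF)$ is bijective.
\end{enumerate}
\end{proposition}
\begin{proof}
If $F$ is invariant then $\ih(R,F)=0$, because all shifts of $R\oo[X]$ are
contractible. The converse holds because $e^*$ factors through $\ih(R,F)$.
So $\DP$ is the right orthogonal of the localizing tensor ideal $\mathcal
N$ generated by $R$. In particular it is closed under limits and cones. It
is closed under direct sums, since $\Omega$ commutes with them. This proves
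1 and 2, with $L$ the localization whose kernel is $\mathcal N$.

Every contractible object lies in $\mathcal N$, being left orthogonal to
$\DP$. Conversely, $\mathcal N$ is generated under colimits by contractible
objects. Hence $\Omega$ preserves $\mathcal N$. It also preserves $\DP$, by
1, and this gives 3. Finally, $u\mathcal N$ is left orthogonal to $uF$,
which gives 4.
\end{proof}

A finite correspondence $\alpha$ from a connected smooth $X$ to $\PP^1$ is
a divisor on $X\times\PP^1$. Its line bundle has the form ${\mathcal
L}_\alpha\boxtimes{\mathcal O}(d)$. For the graph of a morphism $f$ one has
${\mathcal L}_\alpha=f^*{\mathcal O}(1)$. In the rest of this section we
work in $\DP$ and omit $L$ from the notation.

\begin{lemma}\label{chern}
The morphism $\pi\alpha:[X]\sr T$ depends only on the isomorphism class of
${\mathcal L}_\alpha$.
\end{lemma}
\begin{proof}
Suppose ${\mathcal L}_\alpha\cong{\mathcal L}_\beta$. We may add the same
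effective correspondence to both, and a multiple of $X\times\infty$ to
either. So we may assume that $\alpha$ and $\beta$ are the divisors of two
sections $f,g$ of one bundle ${\mathcal L}\boxtimes{\mathcal O}(d)$, neither
of which vanishes identically on a fiber over $X$. Consider the pencil
$$s_0\,x^{d+1}f+s_1\,y^{d+1}g,\qquad(s_0:s_1)\in\PP^1.$$
The two terms have no monomial in $x,y$ in common, so this form does not
vanish identically on any fiber over $\PP^1\times X$. Its divisor is
therefore a finite correspondence from $\PP^1\times X$ to $\PP^1$. At the
two coordinate points it restricts to $\alpha+(d+1)[0]$ and
$\beta+(d+1)[\infty]$. Since $e=0$, these restrictions are equal in $\DP$,
and $\pi[0]=\pi[\infty]=0$.
\end{proof}

\begin{cor}\label{sbu}
Invariant complexes satisfy smooth blow-up excision.
\end{cor}
\begin{proof}
The maps $\gm\times\PP^1\sr\PP^1$ given by $\lambda^2t$ and by $t$ pull
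${\mathcal O}(1)$ back to isomorphic bundles. So Conditions \ref{conds}
hold in $\DP$, and we apply Proposition \ref{ebu} and
\cite[Prop.~2.2]{AHI}.
\end{proof}

\begin{lemma}\label{swap}
The permutation of $T\oo T$ is the identity in $\DP$.
\end{lemma}
\begin{proof}
Let $X$ be smooth, connected and projective. A line bundle generated by
sections $s_0,\dots,s_d$ is ${\mathcal L}_\alpha$ for the divisor $\alpha$
of $\sum s_ix^iy^{d-i}$. Every line bundle on $X$ is a quotient of two such
in $Pic(X)$. So Lemma \ref{chern} gives a homomorphism $c_1:Pic(X)\sr
Hom([X],T)$.

For $a,b:[X]\sr T$ let $a\cdot b:[X]\sr T\oo T$ be the composite of $a\oo
b$ with the diagonal. If $D$ and $D'$ are disjoint divisors then
$c_1(D)\cdot c_1(D')=0$. Indeed, by Lemma \ref{chern} the two classes
factor through $[X]/[X-D]$ and $[X]/[X-D']$, and the diagonal map of
Zariski sheaves $X\sr X/(X-D)\wedge X/(X-D')$ is constant.

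Now let $X$ be the blow-up of $\PP^1\times\PP^1$ at a rational point, with
exceptional curve $E$. Let $a,b$ be the classes of the two rulings and
$\epsilon=c_1(E)$. A ruling which misses the point is disjoint from $E$,
and the strict transforms of the two rulings through the point are disjoint
from each other. Hence
$$a\cdot\epsilon=\epsilon\cdot b=(a-\epsilon)\cdot(b-\epsilon)=0,$$
and so $a\cdot b=-\epsilon\cdot\epsilon$. The right hand side is fixed by
the permutation of $T\oo T$.

It remains to see that $a\cdot b$ is a split epimorphism. It is the
composite of $[X]\sr[\PP^1\times\PP^1]$ with $\pi\oo\pi$. By Corollary
\ref{sbu} the fiber of the first morphism is the summand $T$ of $[E]$. The
morphism $T\sr[X]$ has the retraction $-\epsilon$, because ${\mathcal
O}(-E)$ restricts to ${\mathcal O}(1)$ on $E$. So both factors are split
epimorphisms.
\end{proof}

\subsection{Cancellation theorem}
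From now on $k$ has characteristic zero. The {\em scdh topology} on smooth
$k$-schemes is generated by the Nisnevich coverings and the coverings
$\{Bl_ZX\sr X,\ Z\sr X\}$ with $Z$ smooth. A complex of presheaves which
satisfies Nisnevich descent and smooth blow-up excision is local for this
topology \cite[Example 3.2 and Theorem 3.4]{CHSW}. Call a complex of
presheaves {\em negligible} if the scdh sheaves associated with its
cohomology presheaves are zero. Corollary \ref{sbu} gives the following.

\begin{lemma}\label{negl}
If $N$ is negligible and $F$ is invariant, then $Hom(N,uF)=0$ in the
derived category of presheaves.
\end{lemma}

Fix a smooth scheme $Y$. Let $X$ be smooth, let $U$ be \'etale over
$\PP^1\times X$, and let $t:U\sr\PP^1$ be the first coordinate. For $m\ge1$
define
$$j_m:U\times Y\sr U\times\PP^1\times Y,\qquad(w,y)\mapsto(w,t(w)^m,y).$$
We introduce two groups.
\begin{itemize}
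\item $G_n(X,U)$, for $n\ge2$, consists of the finite correspondences $Z$
from $U$ to $\PP^1\times Y$ such that $j_m^{-1}(supp\,Z)$ is quasi-finite
over $X$ for all $m\ge n$.
\item $\cZ(X,U)$ consists of the cycles on $U\times Y$ all of whose
components are finite over $U$, are quasi-finite over $X$, and dominate a
component of $X$.
\end{itemize}
For fixed $X$ both are sheaves on the small Nisnevich site of
$\PP^1\times X$. They are also contravariant in $X$. Indeed, the finiteness
conditions are stable under base change, and they ensure that inverse
images have the expected dimension. So the pull-back of cycles along
morphisms of smooth schemes is defined, and it is compatible with
composition \cite[Ch.~8]{Ful}. For the same reason
$$j_n^*:G_n(X,U)\sr\cZ(X,U)$$
is defined and is natural in $X$ and $U$. Taking cohomology by means of
Godement resolutions, we obtain objects of $\cS$
$$\Psi_n(Y):X\mapsto R\Gamma_{Nis}(\PP^1\times X,G_n),\qquad
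B(Y):X\mapsto R\Gamma_{Nis}(\PP^1\times X,\cZ),$$
and morphisms $j_n^*:\Psi_n(Y)\sr B(Y)$. Put also
$\Psi(Y)=\ih([\PP^1],[\PP^1\times Y])$, an object of $\cD$.

\begin{lemma}\label{exhaust}
One has $\colim_n\Psi_n(Y)=u\Psi(Y)$.
\end{lemma}
\begin{proof}
Nisnevich cohomology commutes with filtered colimits. So it is enough to
show that every finite correspondence $Z$ from $U$ to $\PP^1\times Y$ lies
in some $G_n(X,U)$.

The image of $supp\,Z$ in $X\times\PP^1\times\PP^1$ is constructible, and
its fibers over $X$ have dimension at most one. Over the generic point of
any irreducible closed subset of $X$ the fiber lies in a curve, and the
equation of this curve serves over a dense open part of that subset. By
noetherian induction, there is an $N$ such that every fiber lies in a curve
of bidegree at most $(N,N)$.

Suppose that $j_m^{-1}(supp\,Z)$ has a fiber of positive dimension over
$X$. This fiber is quasi-finite over the first copy of $\PP^1$, so it
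dominates it. Its image is then dense in the graph of $t\mapsto t^m$, which
forces $m\le N$.
\end{proof}

\begin{lemma}\label{flat}
The presheaf $H^0B(Y)$ is $\zz_{tr}(\PP^1\times Y)$, and the cone of
$H^0B(Y)\sr B(Y)$ is negligible.
\end{lemma}
\begin{proof}
A closed subscheme of $\PP^1\times X\times Y$ which is finite over
$\PP^1\times X$ is proper over $X$. If it is also quasi-finite over $X$
then it is finite over $X$. This gives the first assertion.

Let $X$ be connected, and let $\xi\in H^i(\PP^1\times X,\cZ)$ with $i>0$.
Represent $\xi$ by a cocycle $z\in\cZ(X,U_i)$ on a hypercovering
$U_\bullet$ with terms of finite type. Let $W\subset\PP^1\times X$ be the
closure of the image of $supp\,z$. It is generically finite over $X$. By
flattening \cite{RG} and principalization \cite{Hir}, there is a
composition $X'\sr X$ of blow-ups with smooth nowhere dense centers such
that the strict transform $W'$ of $W$ is flat, and hence finite, over $X'$.

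Every component of the pull-back $z'$ of $z$ dominates $X'$, and so lies
over $W'$. Thus $z'$ is a cocycle with values in the subsheaf of $\cZ$
formed by the cycles lying over $W'$. This subsheaf is the direct image of
a sheaf on $W'$, and a finite morphism has no higher direct images in the
Nisnevich topology. Therefore $\xi$ vanishes on a Nisnevich covering of
$X'$.

The scheme $X'$ and the centers of the blow-ups form an scdh covering of
$X$, and the centers have smaller dimension than $X$. By induction on the
dimension, $\xi$ vanishes on an scdh covering of $X$.
\end{proof}

By Lemmas \ref{negl} and \ref{flat}, the morphism
$$H^0B(Y)=\zz_{tr}(\PP^1\times Y)\sr\zz_{tr}(Y)\sr uL[Y]$$
extends uniquely to $B(Y)$. Composing with $j_n^*$, we obtain the traces
$$\rho_n:\Psi_n(Y)\sr uL[Y].$$
We do not need any compatibility between the traces for different $n$. Let
$\eta:[Y]\sr\Psi(Y)$ be adjoint to $\theta\oo id_Y$.

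\begin{lemma}\label{trace}
\begin{enumerate}
\item The morphism $u\eta$ has compatible lifts $\eta_n:u[Y]\sr\Psi_n(Y)$,
and $\rho_n\eta_n$ is the canonical morphism $u[Y]\sr uL[Y]$.
\item For a smooth scheme $W$, the canonical pairing
$u\Psi(Y)\oo\zz[W]\sr u\Psi(Y\times W)$ is the colimit of pairings
$\Psi_n(Y)\oo\zz[W]\sr\Psi_n(Y\times W)$. The traces intertwine the latter
with the canonical pairing $uL[Y]\oo\zz[W]\sr uL[Y\times W]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The morphism $\eta$ takes a correspondence $y$ from $X$ to $Y$ to
$(\Delta-\PP^1\times\infty)\times y$, where $\Delta$ is the diagonal of
$\PP^1\times\PP^1$. This lies in $G_n(X,\PP^1\times X)$ for $n\ge2$. Its
image under $j_n^*$ is $D\times y$, where $D$ is a divisor on $\PP^1$ of
degree $(n+1)-n=1$. The projection of $D\times y$ to $X\times Y$ is $y$.
This proves 1.

A morphism $X\sr W$ acts on the cycles in $G_n$ and in $\cZ$ by
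push-forward along its graph. This defines the pairings for $\Psi_n$ and
for $B$, and they commute with $j_n^*$. The two resulting morphisms
$B(Y)\oo\zz[W]\sr uL[Y\times W]$ agree on $H^0B(Y)\oo\zz[W]$. The tensor
product of a negligible complex with $\zz[W]$ is negligible, so they are
equal by Lemma \ref{negl}.
\end{proof}

The traces are morphisms in $\cS$, and we have to compare them with the
localization $L$, which is formed in $\cD$. For $A$ in $\cS$ put $\Lambda
A=uL(A^{tr})$. The functor $\Lambda$ preserves colimits, by Proposition
\ref{loc}. By adjunction, any morphism $A\sr uF$ with $F$ invariant extends
canonically along $A\sr\Lambda A$.

For $G$ in $\cD$, let $\varepsilon:\Lambda uG\sr uLG$ be the extension of
$uG\sr uLG$. By Proposition \ref{loc}(4), the morphism $uG\sr\Lambda uG$
extends uniquely to a morphism
$$s:uLG\sr\Lambda uG.$$
The uniqueness shows that $s$ is natural in $G$ and that $\varepsilon
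s=id$.

Let $A$ be a compact object of $\cS$, and let $f:[\PP^1]\oo
A^{tr}\sr[\PP^1\times Y]$ be a morphism in $\cD$. It corresponds to a
morphism $A\sr u\Psi(Y)$. By Lemma \ref{exhaust} this lifts to $\Psi_n(Y)$
for large $n$, and any two lifts agree after increasing $n$. Composing with
$\rho_n$, we get morphisms
$$\rho_n(f):A^{tr}\sr L[Y],$$
which are well defined and additive in $f$ for large $n$.

\begin{lemma}\label{rules}
The following hold for all sufficiently large $n$.
\begin{enumerate}
\item $\rho_n(\theta\oo g)=Lg$ for a morphism $g:A^{tr}\sr[Y]$ in $\cD$.
\item $\rho_n(f\oo g)=\rho_n(f)\oo g$ for a morphism $g$ of smooth schemes.
\item If $Lf=0$ then $\rho_n(f)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements follow from Lemma \ref{trace}. For the third,
Proposition \ref{loc}(3) gives $L\Psi(Y)=\ih([\PP^1],L[\PP^1\times Y])$. So
the hypothesis says that $A\sr uL\Psi(Y)$ is zero. Composing with $s$, we
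find that
$$A\sr\Lambda u\Psi(Y)=\colim_n\Lambda\Psi_n(Y)$$
is zero. As $A$ is compact, $A\sr\Lambda\Psi_n(Y)$ is zero for large $n$.
But $\rho_n$ factors through $\Lambda\Psi_n(Y)$.
\end{proof}

\begin{theorem}\label{mainB}
Let $k$ be a field of characteristic zero. Then the functor $K\mapsto T\oo
K$ on $\DP$ is fully faithful.
\end{theorem}
\begin{proof}
We must show that the unit $K\sr\Omega L(T\oo K)$ is an isomorphism. Both
sides preserve colimits, so we may take $K=L[Y]$. Put
$\Phi(Y)=\Omega(T\oo[Y])$ and let $\eta_0:[Y]\sr\Phi(Y)$ be the unit in
$\cD$. By Proposition \ref{loc}(3), our task is to show that $L\eta_0$ is
an isomorphism. We check that it is bijective on the groups $H^j(X,-)$ for
all smooth $X$ and all $j$. The morphisms $\iota$ and $\pi$ make $\Phi(Y)$
a direct summand of $\Psi(Y)$, and they identify $\eta_0$ with $\eta$.

{\em Injectivity.} Let $y\in H^j(X,L[Y])$ be killed by $L\eta$. By
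naturality of $s$, the class $s(y)$ of $\Lambda u[Y]$ vanishes in
$\colim_n\Lambda\Psi_n(Y)$. So it is killed by $\Lambda\eta_n$ for some
$n$. By Lemma \ref{trace}(1), the composite of $\Lambda\eta_n$ with the
extension of $\rho_n$ to $\Lambda\Psi_n(Y)$ is $\varepsilon$. Hence
$y=\varepsilon s(y)=0$.

{\em Surjectivity.} Let $A$ be a compact object of $\cS$. A morphism $A\sr
u\Phi(Y)$ corresponds to a morphism $f_0:T\oo A^{tr}\sr T\oo[Y]$. Put
$f=(\iota\oo id)f_0(\pi\oo id)$, and let
$$f':A^{tr}\oo[\PP^1]\sr[Y\times\PP^1]$$
be $f$ with the factors interchanged. Consider the two morphisms
$$f\oo\theta,\ \theta\oo f':\ [\PP^1]\oo A^{tr}\oo[\PP^1]\sr
[\PP^1\times Y\times\PP^1].$$
Both are extended by zero from morphisms $T\oo A^{tr}\oo T\sr T\oo[Y]\oo
T$. These differ by the permutations of the two copies of $T$ in the source
and in the target. By Lemma \ref{swap}, $L(f\oo\theta)=L(\theta\oo f')$.

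We apply Lemma \ref{rules} with $A\oo\zz[\PP^1]$ and $Y\times\PP^1$ in
place of $A$ and $Y$. Since $\theta$ is a difference of two morphisms of
schemes, we get for large $n$
$$\rho_n(f)\oo\theta=\rho_n(f\oo\theta)=\rho_n(\theta\oo f')=Lf'.$$
So $Lf_0=id_T\oo\rho_n(f)$. This means that $A\sr uL\Phi(Y)$ factors
through $uL\eta_0$.

Let $C$ be the cone of $L\eta_0$, and write $u\Phi(Y)$ as a filtered
colimit of compact objects $A_i$. We have just shown that each $A_i\sr uC$
is zero. Hence so is its canonical extension $\Lambda A_i\sr uC$. It
follows that the composite
$$\colim_i\Lambda A_i=\Lambda u\Phi(Y)\xrightarrow{\ \varepsilon\ }
uL\Phi(Y)\sr uC$$
is zero on $H^j(X,-)$. As $\varepsilon$ has a section, $L\Phi(Y)\sr C$ is
zero on these groups. This is the required surjectivity.
\end{proof}

Let $\Sigma^\infty:\cD\sr\cD[T^{-1}]$ be the canonical functor and
$\Omega^\infty$ its right adjoint. Call an object of $\cD[T^{-1}]$ {\em
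effective} if it lies in the localizing subcategory generated by the
objects $\Sigma^\infty[X]$.

\begin{cor}\label{recog}
Let $k$ be a field of characteristic zero. Then
$\Omega^\infty\Sigma^\infty=L$, and $\Omega^\infty$ restricts to an
equivalence from the effective objects of $\cD[T^{-1}]$ to $\DP$. In
particular, a complex with transfers has the form $\Omega^\infty E$ if and
only if it is $\PP^1$-homotopy invariant.
\end{cor}
\begin{proof}
By Lemma \ref{ezero} we have $e=0$ in $\cD[T^{-1}]$. Since $R$ is
contractible, $\Sigma^\infty R=0$. So $\Sigma^\infty$ factors through $L$,
and $\cD[T^{-1}]=\DP[T^{-1}]$. By Lemma \ref{swap}, the cyclic permutation
of $T^{\oo3}$ is the identity in $\DP$. Therefore $\DP[T^{-1}]$ is the
colimit, in presentable categories, of the sequence
$$\DP\xrightarrow{T\oo-}\DP\xrightarrow{T\oo-}\cdots$$
by \cite[Cor.~2.22]{Rob}. These functors preserve compact objects, and they
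are fully faithful by Theorem \ref{mainB}. Hence $\DP\sr\DP[T^{-1}]$ is
fully faithful. It preserves colimits, so its image consists of the
effective objects. All the assertions follow.
\end{proof}

\begin{remark}\rm
The proof of Proposition \ref{loc}(3), with $[\A^1]/[0]$ in place of $R$
and $\A^1$-homotopies in place of $\PP^1$-homotopies, shows that $\Omega$
commutes with $\A^1$-localization. So Theorem \ref{mainB} contains the
cancellation theorem for $DM^{eff}(k)$ in characteristic zero. The
hypothesis on the characteristic enters only through resolution of
singularities, in Lemmas \ref{negl} and \ref{flat}.
\end{remark}

\end{document}
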